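\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fP}{\mathfrak P}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\cO}{\mathcal O}
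\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\bA}{\mathbf A}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Multiplicity one for generalized Whittaker models]{Multiplicity one for generalized Whittaker models of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Shalika's multiplicity one theorem to non-generic representations of real reductive groups. Let $\pi$ be irreducible and let $\cO$ be a real nilpotent orbit in the open part of its annihilator variety. The continuous generalized Whittaker functionals attached to $\cO$ form a module over the finite $W$-algebra, and also over a finite-dimensional semisimple algebra obtained in the same way from all adjoint-finite operators on $\pi$. We prove that this module is multiplicity free over the second algebra. If the centralizer of $\cO$ in the complex adjoint group is connected, the module is zero or irreducible over the $W$-algebra itself.

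The proof needs a condition on the real components of the centralizer. The results cover all irreducible representations of $Sp_{2n}(\R)$, $SO(p,q)$, the general linear groups over $\R$ and $\mathbb H$, and all complex groups. They also cover all orbits with connected centralizer in inner forms of split groups. A parallel result holds for the coefficients of the associated cycle.
\end{abstract}

\maketitle

\section{Introduction}

An irreducible representation of a quasi-split real group has at most one continuous Whittaker functional, up to a scalar \cite{Sha}. Only the generic representations have one. For the others the substitute is a degenerate or generalized Whittaker functional, attached to a smaller nilpotent orbit.

For $GL_n$ over a $p$-adic field, every irreducible representation has a unique functional of this kind at its largest orbit \cite{Zel,MW}. Aizenbud, Gourevitch and Sahi \cite{AGS} developed archimedean derivatives and deduced uniqueness of degenerate functionals for unitary representations of $GL_n(\R)$ and $GL_n(\C)$. They asked what happens for arbitrary irreducible representations \cite[\S3.1, Question (4)]{AGS}. We study uniqueness for generalized functionals, and for general reductive groups.

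Over $\R$ these functionals are not literally unique. For the zero orbit and a finite-dimensional $\pi$, every linear form on $\pi$ qualifies. But in that example the space of functionals is irreducible under the enveloping algebra, and this is the statement that generalizes.

Let $G$ be the group of real points of a connected reductive group over $\R$, and let $\U$ be the enveloping algebra of its complexified Lie algebra $\g$. A real nilpotent orbit $\cO$ determines a unipotent subgroup $U$ and a character $\psi$ of its Lie algebra $\fu$ (see \S\ref{ss:not}). Put $\fu_\psi=\{Y-\psi(Y):Y\in\fu\}$. For a Casselman--Wallach representation $\pi$, let
\[
\Wh_\cO(\pi)=\{\ell:\pi\to\C\ \text{continuous and linear}\ :\ \ell(\fu_\psi\pi)=0\}.
\]
The finite $W$-algebra $\W=(\U/\fu_\psi\U)^{\ad\fu}$ acts on this space on the right. We may also replace $\U$ by the algebra $\cD(\pi)$ of all operators on $\pi$ that generate, under conjugation, a finite-dimensional algebraic representation of $G$. This gives a right action of
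\[
\W(\pi)=(\cD(\pi)/\fu_\psi\cD(\pi))^{\ad\fu},
\]
through which the action of $\W$ factors.

Let $\cO_\C$ be the complexification of $\cO$, and let $A$ be the component group of the centralizer of one of its points in the complex adjoint group. Write $\Prim_\cO$ for the set of primitive ideals of $\U$ with associated variety $\overline{\cO_\C}$. Losev \cite{Los11} attaches to each $I\in\Prim_\cO$ an $A$-orbit $\Irr(I)$ of finite-dimensional simple $\W$-modules. We denote their number by $n(I)$ and their common dimension by $d(I)$.

Our hypothesis is that $\cO$ is \emph{full} (Definition \ref{def:full}). For an inner form of a split group, this means that every component of the reductive centralizer in the adjoint group has a real point.

\begin{example*}
The following orbits are full (Lemma \ref{lem:examples}).
\begin{enumerate}
\item All orbits of $Sp_{2n}(\R)$, $SO(p,q)$, $GL_n(\R)$ and $GL_n(\mathbb H)$, and of any group with the same derived Lie algebra.
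\item All orbits with $A=1$ in an inner form of a split group. This applies to every real form of $G_2$, $F_4$, $E_7$ and $E_8$.
\item The regular orbits of a quasi-split group.
\end{enumerate}
\end{example*}

\begin{introthm}\label{thm:main}
Let $\pi$ be an irreducible Casselman--Wallach representation of $G$ whose annihilator $I$ lies in $\Prim_\cO$. Assume that $\cO$ is full or that $G$ is a complex group.
\begin{enumerate}
\item\label{it:free} The algebra $\W(\pi)$ is finite-dimensional and semisimple, and $\Wh_\cO(\pi)$ is a multiplicity free $\W(\pi)$-module.
\item\label{it:bound} As a $\W$-module, $\Wh_\cO(\pi)$ is a direct sum of modules $V\in\Irr(I)$. The multiplicity of $V$ is at most the order of its stabilizer $A_V\subset A$. In particular $\dim\Wh_\cO(\pi)\le |A|\,d(I)$.
\item\label{it:irr} If $A=1$, then $\Wh_\cO(\pi)$ is zero or an irreducible $\W$-module.
\item\label{it:sph} If $\pi$ has a nonzero vector fixed by a maximal compact subgroup, then $\Wh_\cO(\pi)$ is multiplicity free over $\W$.
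\end{enumerate}
\end{introthm}

Let $\cO_K$ be the Kostant--Sekiguchi orbit of $\cO$, normalized as in \S\ref{ss:not}, and let $\mult(\pi)$ be its coefficient in the associated cycle of $\pi$. By \cite{SV00}, the numbers $\mult(\pi)$ are the leading coefficients of the character of $\pi$ at the identity.

\begin{introthm}\label{thm:cycle}
Let $\pi$ be irreducible with annihilator $I\in\Prim_\cO$, and let $\cO$ be full. Then $\mult(\pi)=k\,d(I)$ for an integer $0\le k\le|A|$. In particular, if $A=1$, a nonzero coefficient equals $d(I)$ and so depends only on the annihilator.
\end{introthm}

\begin{remark*}$ $
\begin{enumerate}[(i)]
\item For a regular orbit, $\W$ is the center of $\U$, and part \eqref{it:irr} is Shalika's theorem. We do not use that theorem.
\item There is no assumption of unitarity, and none on the infinitesimal character.
\item Linearity of $G$ is essential. A genuine principal series of the double cover of $SL_3(\R)$ has a two-dimensional space of Whittaker functionals, although $A=1$ and $d(I)=1$.
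\item We prove uniqueness and do not address existence. For $GL_n(\R)$ and $GL_n(\C)$ existence is \cite[Theorem E]{GGS}.
\item We have not been able to remove the hypothesis of fullness. It fails for some orbits of $U(p,q)$ and $Sp(p,q)$, for instance.
\end{enumerate}
\end{remark*}

\subsection{Related results}
Generalized Gelfand--Graev representations were introduced by Kawanaka \cite{Kaw}. Over finite fields, Lusztig \cite{Lus} showed that multiplicities at the largest orbit are governed by component groups. Part \eqref{it:bound} of Theorem \ref{thm:main} is a real counterpart of this.

For real groups, the regular orbit was treated by Shalika and by Kostant \cite{Kos}. Yamashita \cite{Yam88} proved multiplicity one theorems for certain orbits of Hermitian groups. Matumoto \cite{Mat87} showed that there are no functionals for orbits outside the annihilator variety. For unitary representations of $GL_n$, the space $\Wh_\cO(\pi)$ is one-dimensional by \cite[Theorem F]{GGS}, which builds on \cite{AGS}. The survey \cite{GS} points to the connection with $W$-algebras.

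In analogy with \cite{MW}, one expects that $\dim\Wh_\cO(\pi)=\mult(\pi)$. See \cite{Mat92} for the largest real orbits and \cite{Yam01} for unitary highest weight modules. We need one inequality of this kind and prove it below (Theorem \ref{thm:an}). That formula would not by itself give a multiplicity one statement, since it does not say how large $\mult(\pi)$ is.

We rely on the theory of Harish-Chandra bimodules over $W$-algebras, due to Ginzburg \cite{Gin} and Losev \cite{Los11}. The restriction of Harish-Chandra modules to a slice, with its anti-involution, is from \cite[\S6.1]{Los15}. It is studied in \cite{LY} when the boundary of the orbit has large codimension. We make no assumption on the boundary.

\subsection{Structure of the proof}
The central object is the spherical module
\[
M_I=\U/(I+\U\fk),\qquad I\in\Prim_\cO ,
\]
where $\fk$ is the complexified Lie algebra of a maximal compact subgroup $K$. There are three steps.

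First we show that $\mult(M_I)\le n(I)d(I)$. This is Gelfand's trick for the pair $(G,K)$, carried out on the slice to $\cO_\C$. It gives a $W$-algebra version of the fact that a finite-dimensional irreducible representation has at most one $K$-fixed line.

Next we show that $\dim\Wh_\cO(M_I)\le\mult(M_I)$. The functionals become functions on $G/K$. We multiply such a function by a growing weight and rescale it around the maximum of the product. An inequality for the moment map forces the frequency of the limit to be the Kostant--Sekiguchi point.

These two steps show that $\Wh_\cO(M_I)$ is multiplicity free. Finally, since $G$ is linear, the tensor product of $\pi$ with some finite-dimensional representation has a $K$-fixed vector. This links $\pi$ to a module $M_{I'}$ by a Harish-Chandra bimodule, along which we transfer the result.

\subsection{Structure of the paper}
In \S\ref{sec:prel} we fix notation and state the results we quote. In \S\ref{sec:main} we formulate the two inequalities and deduce Theorem \ref{thm:main}. The first inequality and Theorem \ref{thm:cycle} are proved in \S\ref{sec:alg}, and the second inequality in \S\ref{sec:an}. Appendix \ref{app} contains two computations with $\mathfrak{sl}_2$-triples.

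\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}\label{ss:not}
\begin{itemize}
\item Gothic letters denote complexified Lie algebras, and the subscript $\R$ denotes real points. We fix a Cartan involution $\theta$, with $K=G^\theta$ and $\g=\fk\oplus\p$.
\item We identify $\g^*$ with $\g$ by an invariant form $\kappa$ extending the Killing form of $[\g,\g]$, such that $|Y|^2=-\kappa(Y,\theta\bar Y)$ is positive definite.
\item We fix a real $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f\in\cO$, $\theta e=-f$ and $\theta h=-h$ \cite[\S9.4]{CM}. Let $\g_j$ be the $j$-eigenspace of $\ad h$, and put $\fn=\g_{\ge1}$, $\fm=\g_{\ge2}$.
\item We choose a subspace $\fy\subset\g_1$, defined over $\R$ and Lagrangian for $\kappa(f,[\cdot,\cdot])$. Then $\fu=\fy\oplus\fm$, $U=\exp\fu_\R$ and $\psi(Y)=i\kappa(f,Y)$. We define $\fm_\psi$ in the same way as $\fu_\psi$.
\item We put
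\[
\xi_0=-h+i(e+f)\in\p\cap\cO_\C,\qquad \cO_K=\Ad(K_\C)\xi_0 .
\]
Note that $\xi_0|_\fu=\psi$. The variety $\p\cap\cO_\C$ is smooth of dimension $\frac12\dim\cO_\C$, and $\cO_K$ is open in it.
\item For a Harish-Chandra module $M$ killed by an ideal in $\Prim_\cO$, we write $\mult(M)$ for the multiplicity of $\gr M$ along $\cO_K$.
\item We pass freely between Harish-Chandra modules and their Casselman--Wallach globalizations \cite[\S11.6]{Wal}. The space $\Wh(M)=\Wh_\cO(M)$ always consists of continuous functionals on the globalization.
\end{itemize}
The center of $\g$ acts by scalars on every module below, and on each side of every bimodule. So results stated for semisimple Lie algebras apply.

\subsection{Full orbits}
Let $C$ be a Chevalley involution of $[\g,\g]$. Let $\widetilde{\mathbf G}\subset\operatorname{Aut}([\g,\g])$ be the group generated by $C\theta$ and the inner automorphisms. It is connected exactly when the derived group of $G$ is an inner form of a split group.

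Let $\widetilde Q$ be the stabilizer of $(e,h,f)$ in $\widetilde{\mathbf G}$, and let $Q\subset\widetilde Q$ be its subgroup of inner automorphisms. Thus $A=Q/Q^\circ$.

\begin{defn}\label{def:full}
The orbit $\cO$ is \emph{full} if every connected component of $\widetilde Q$ contains an automorphism defined over $\R$.
\end{defn}

The group $\widetilde Q(\R)$ is algebraic and $\theta$-stable, so it has a Cartan decomposition. Hence, if $\cO$ is full, every component of $\widetilde Q$ contains a real automorphism that commutes with $\theta$.

\begin{lemma}\label{lem:examples}
The orbits listed in the Example of the introduction are full.
\end{lemma}
\begin{proof}
In case (2), $\widetilde Q=Q$ is connected. This includes all orbits of $GL_n(\R)$ and $GL_n(\mathbb H)$.

For $Sp_{2n}(\R)$ and $SO(p,q)$, the group $\widetilde{\mathbf G}$ lies in the image of the complex isometry group. The centralizer of the triple in the real isometry group is a product of groups $O(a,b)$ and $Sp_{2c}(\R)$ \cite[\S9.3]{CM}. Such a product meets every component of its complexification.

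In case (3), we may assume that the triple comes from a pinning defined over $\R$, since the regular real orbits are conjugate under the real points of the adjoint group. Then $Q=1$, and $\widetilde Q$ is generated by the pinned automorphism that induces the Galois action on the Dynkin diagram. This automorphism is real.
\end{proof}

\subsection{$W$-algebras and Harish-Chandra bimodules}
A Harish-Chandra bimodule is a finitely generated $\U$-bimodule $B$ on which $\ad\g$ acts locally finitely. Put
\[
B_\dagger=(B/\fu_\psi B)^{\ad\fu},
\]
so that $\W=\U_\dagger$. The following theorem collects results of Skryabin \cite[Appendix]{Pre}, Gan--Ginzburg \cite{GG}, Ginzburg \cite[\S4]{Gin} and Losev \cite[Theorems 1.2.2 and 1.3.1, \S3.5]{Los11}. Those papers use left ideals. The principal anti-automorphism of $\U$ converts their statements to ours.

\begin{thm}\label{thm:dagger}$ $
\begin{enumerate}
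\item\label{d:tensor} The functor $B\mapsto B_\dagger$ is exact, and $B/\fu_\psi B=B_\dagger\,\U$. The natural map $B_\dagger\otimes_\W B'_\dagger\to(B\otimes_\U B')_\dagger$ is an isomorphism.
\item\label{d:Q} The natural map $(B/\fm_\psi B)^{\ad\fn}\to B_\dagger$ is an isomorphism. Hence $\widetilde Q$ acts on $\W$, and the preimage $Q_{sc}$ of $Q$ in the simply connected group acts on $B_\dagger$. The Lie algebra of $Q$ acts on $\W$ and on $B_\dagger$ by commutators with elements of $\W$.
\item\label{d:sub} Suppose that the associated variety of $B$ lies in $\overline{\cO_\C}$. Then $\dim B_\dagger$ is the multiplicity of $B$ along $\cO_\C$. Every $Q_{sc}$-stable sub-bimodule of $B_\dagger$ equals $B'_\dagger$ for a sub-bimodule $B'\subset B$.
\item\label{d:prim} For $I\in\Prim_\cO$, the quotient $(\U/I)_\dagger$ of $\W$ is a finite-dimensional semisimple algebra. Its simple right modules form a single $A$-orbit, denoted $\Irr(I)$.
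\end{enumerate}
\end{thm}

In particular, if $I\in\Prim_\cO$ kills $M$, then $\Wh(M)$ is a direct sum of modules in $\Irr(I)$.

The $\W$-module $\Wh(M)$ does not depend on $\fy$. Indeed, the Hausdorff $(\fm,\psi)$-coinvariants of the globalization form a smooth representation of moderate growth of a Heisenberg group, with a fixed nontrivial central character. By the smooth Stone--von Neumann theorem \cite{dC}, this representation is the completed tensor product of the oscillator representation with a multiplicity space. By \eqref{d:Q}, $\W$ acts on the multiplicity space. Its dual is $\Wh(M)$ for every $\fy$. Compare \cite[\S2]{GGS}.

\subsection{Adjoint-finite operators}\label{ss:D}
Below, $E$ denotes a finite-dimensional algebraic representation of $G$. For Harish-Chandra modules $M,M'$, let $\cD(M,M')\subset\Hom_\C(M,M')$ be the sum of the images of all $(\g,K)$-maps $E\to\Hom_\C(M,M')$. Put $\cD(M)=\cD(M,M)$.

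These operators can be composed. They come from morphisms $E\otimes M\to M'$, so they extend continuously to the globalizations. Therefore composition gives a pairing
\[
\Wh(M')\times\cD(M,M')_\dagger\to\Wh(M),\qquad(\ell,b)\mapsto\ell b .
\]
The bimodule $\cD(M,M')$ has finite multiplicities under the adjoint action, and the center of $\U$ acts on both sides through finite-dimensional quotients. So it is a Harish-Chandra bimodule of finite length \cite[Kap.~6]{Jan}. Its sub-bimodules are $K$-stable, because $G$ lies in a connected algebraic group.

\begin{lemma}\label{lem:prime}
Let $\pi$ be irreducible with annihilator in $\Prim_\cO$. Then $\mathcal J_\dagger=\W(\pi)$ for every nonzero two-sided ideal $\mathcal J\subset\cD(\pi)$. The algebra $\W(\pi)=\cD(\pi)_\dagger$ is finite-dimensional and semisimple.
\end{lemma}
\begin{proof}
A nonzero ideal $\mathcal J$ satisfies $\mathcal J\pi=\pi$ on $K$-finite vectors. So the Noetherian algebra $\cD(\pi)$ is prime. By \cite{BK}, $\cD(\pi)/\mathcal J$ has smaller Gelfand--Kirillov dimension than $\cD(\pi)$. Theorem \ref{thm:dagger}\eqref{d:sub} now gives $(\cD(\pi)/\mathcal J)_\dagger=0$ and $0<\dim\W(\pi)<\infty$.

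The radical of $\W(\pi)$ is $Q_{sc}$-stable, so it equals $B_\dagger$ for a sub-bimodule $B\subset\cD(\pi)$. If $B\ne0$, then
\[
\W(\pi)=(\cD(\pi)B\cD(\pi))_\dagger=\W(\pi)B_\dagger\W(\pi)=B_\dagger ,
\]
which is impossible for the radical of a nonzero unital algebra.
\end{proof}

\section{Main results}\label{sec:main}

For $I\in\Prim_\cO$ we regard $M_I=\U/(I+\U\fk)$ as a Harish-Chandra module, with $K$ acting by $\Ad$. It is generated by a $K$-fixed vector $v_0$. The next two theorems are proved in \S\ref{sec:alg} and \S\ref{sec:an}.

\begin{thm}\label{thm:alg}
If $\cO$ is full, then $\mult(M_I)\le n(I)\,d(I)$.
\end{thm}

\begin{thm}\label{thm:an}
For every $\cO$ we have $\dim\Wh(M_I)\le\mult(M_I)$.
\end{thm}

If $M_I\neq0$, its restriction to $[\g,\g]$ is the module of the same kind for $[\g,\g]$. Its globalization does not change on passing to the identity component of the derived group. So in these two theorems, and in the next corollary, we may assume that $G$ is semisimple and adjoint.

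\begin{cor}\label{cor:sph}
If $\cO$ is full or $G$ is complex, then $\Wh(M_I)$ is a multiplicity free $\W$-module.
\end{cor}
\begin{proof}
Let $k\in Q\cap K$. It acts on $M_I$ and carries the functionals for $\fy$ to the functionals for $\Ad(k)\fy$, twisting the action of $\W$ by $k$. Since $\Wh(M_I)$ does not depend on $\fy$, the multiplicity of $V\in\Irr(I)$ in it is constant on $(Q\cap K)$-orbits.

If $\cO$ is full, there is only one such orbit. The common multiplicity $c$ satisfies $c\,n(I)d(I)\le\mult(M_I)\le n(I)d(I)$, so $c\le1$.

Let $G$ be complex. Then $\g$ is a sum of two factors interchanged by $\theta$. The ideal $I$ is given by a pair $(I',I'')$, and $\Irr(I)=\Irr(I')\times\Irr(I'')$. Write $n',d',n'',d''$ for the corresponding numbers. The module $\gr M_I$ is cyclic over the symmetric algebra of either factor. So Theorem \ref{thm:dagger}\eqref{d:sub} and \eqref{d:prim} give
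\[
\mult(M_I)\le\min(n'd'^2,\,n''d''^2)\le\max(n',n'')\,d'd'' .
\]
The group $Q\cap K$ is transitive on $\Irr(I')$ and on $\Irr(I'')$. So each of its orbits in $\Irr(I)$ has at least $\max(n',n'')$ elements, of dimension $d'd''$. Theorem \ref{thm:an} completes the proof.
\end{proof}

\subsection{From spherical modules to arbitrary representations}
Fix $\pi$ and $I$ as in Theorem \ref{thm:main}. The next lemma is where linearity of $G$ enters.

\begin{lemma}\label{lem:link}
There exist $I'\in\Prim_\cO$ and a simple sub-bimodule $B\subset\cD(M_{I'},\pi)$ with left annihilator $I$ and right annihilator $I'$. Moreover, $M_{I'}$ has a quotient $M$ such that $\cD(M,\pi)\,\cD(\pi,M)\ne0$.
\end{lemma}
\begin{proof}
Every $K$-type occurs in some algebraic representation of $G$. So some $\pi\otimes E$ has a nonzero $K$-fixed vector. Let $M_0$ be the submodule it generates. Contraction with $E^*$ shows that $\cD(M_0,\pi)\ne0$. Choose a simple sub-bimodule $B$ of it.

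Since $BM_0=\pi$, the left annihilator of $B$ is $I$. Its right annihilator $I'$ is primitive and has the same associated variety \cite[Kap.~7 and 17]{Jan}. The operators in $B$ vanish on $I'M_0$, and $M_0/I'M_0$ is a quotient of $M_{I'}$. This proves the first assertion.

An irreducible adjoint submodule of $B$ gives a nonzero morphism $M_{I'}\to\pi\otimes E$, with a new, irreducible $E$. Let $M$ be its image and let $\pi_1\subset M$ be irreducible.

By a theorem of Adams \cite{Ada}, $G$ has an involution that takes every irreducible representation to its contragredient. Take the contragredient of the inclusion $\pi_1\subset\pi\otimes E$ and twist by this involution. We obtain a surjection $\pi\otimes E\to\pi_1$. So a nonzero endomorphism of $\pi\otimes E$ factors through $M$. Its matrix entries, in a basis of $E$, lie in $\cD(M,\pi)\cD(\pi,M)$.
\end{proof}

\begin{lemma}\label{lem:B}
Let $B$ be as in Lemma \ref{lem:link}, and write
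\[
B_\dagger=\bigoplus_{V\in\Irr(I),\ V'\in\Irr(I')}V^*\otimes\rho_{V,V'}\otimes V' .
\]
Then $\sum_{V'}\dim\rho_{V,V'}\le|A_V|$ for every $V$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:dagger}\eqref{d:sub}, $B_\dagger$ is simple as a $Q_{sc}$-equivariant bimodule. So the pairs with $\rho_{V,V'}\ne0$ form one $A$-orbit. The stabilizer of such a pair acts on $\End(\rho_{V,V'})$ and fixes only the scalars.

The identity component acts trivially on this algebra, by Theorem \ref{thm:dagger}\eqref{d:Q}. So does the center of the simply connected group, which acts on $B$ by a character. Thus $\rho_{V,V'}$ is an irreducible projective representation of $A_V\cap A_{V'}$, and the sum is at most $[A_V:A_V\cap A_{V'}]\cdot|A_V\cap A_{V'}|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In part \eqref{it:sph}, $\pi$ is a quotient of $M_I$. So $\Wh(\pi)\subset\Wh(M_I)$ and Corollary \ref{cor:sph} applies.

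For part \eqref{it:bound}, consider the map of right $\W$-modules
\[
\Wh(\pi)\to\Hom_\W(B_\dagger,\Wh(M_{I'})),\qquad\ell\mapsto(b\mapsto\ell b).
\]
If $\ell B_\dagger=0$, then $\ell B=0$ by Theorem \ref{thm:dagger}\eqref{d:tensor}. Since $BM_{I'}$ is dense in $\pi$, this gives $\ell=0$. So the map is injective. By Corollary \ref{cor:sph} and Lemma \ref{lem:B}, $V$ occurs at most $|A_V|$ times in its target. This proves \eqref{it:bound}, and \eqref{it:irr} is a special case.

We turn to part \eqref{it:free}. By Lemma \ref{lem:prime}, it is enough to show that $\End_{\W(\pi)}(\Wh(\pi))$ is commutative. Take $M$ from Lemma \ref{lem:link}. Below, $a$ ranges over $\cD(M,\pi)_\dagger$ and $b$ over $\cD(\pi,M)_\dagger$. The product $\cD(M,\pi)\cD(\pi,M)$ is a nonzero ideal of $\cD(\pi)$. By Lemma \ref{lem:prime} and Theorem \ref{thm:dagger}\eqref{d:tensor}, we can write $1=\sum a_jb_j$ in $\W(\pi)$.

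Let $T\subset\Wh(M)$ be the span of the functionals $\ell a$ with $\ell\in\Wh(\pi)$. Let $T_0\subset T$ be the subspace killed by all $b$. The $\W$-module $T/T_0$ is a subquotient of $\Wh(M_{I'})$. It is therefore semisimple and multiplicity free, and $\End_\W(T/T_0)$ is commutative.

For $\phi\in\End_{\W(\pi)}(\Wh(\pi))$ put
\[
\tilde\phi\Big(\sum\ell_j a'_j\Big)=\sum\phi(\ell_j)a'_j\quad\text{in }T/T_0 .
\]
This is well defined, since $\sum\ell_ja'_jb=0$ implies $\sum\phi(\ell_j)a'_jb=0$. The map $\phi\mapsto\tilde\phi$ is an algebra homomorphism to $\End_\W(T/T_0)$. If $\tilde\phi=0$, then $\phi(\ell)=\sum\phi(\ell)a_jb_j=0$ for all $\ell$. So the homomorphism is injective.
\end{proof}

\subsection{Conjectures and questions}
Fullness is used in two places: in Corollary \ref{cor:sph}, and in Lemma \ref{lem:dual} below.

\begin{conj}
Theorems \ref{thm:main} and \ref{thm:cycle} hold for all real nilpotent orbits.
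\end{conj}

It would also be useful to know when $\W\to\W(\pi)$ is surjective. Whenever it is, Theorem \ref{thm:main}\eqref{it:free} gives multiplicity one over $\W$ itself. Is this always so for $Sp_{2n}(\R)$?

\section{Gelfand's trick on the slice (Theorems \ref{thm:alg} and \ref{thm:cycle})}\label{sec:alg}

This section is algebraic, and we replace $\g$ by $[\g,\g]$.

\subsection{Completions}
Let $\U_\hbar$ be the Rees algebra of $\U$. It is generated over $\C[\hbar]$ by $\g$, with relations $YZ-ZY=\hbar[Y,Z]$. Let $\cR$ be its completion at the point $\xi_0$, $\hbar=0$. For a module or bimodule $M$ with a good filtration, $\widehat M$ denotes the completed Rees module. We use filtrations stable under $K$ for modules, and under $\ad\g$ for bimodules. The algebra $\cR$ is Noetherian and completion is exact \cite[\S2.4]{Los11}.

Let $\KK$ be an algebraic closure of $\C((\hbar))$. The subscript $\KK$ denotes extension of scalars from $\C[[\hbar]]$ to $\KK$.

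The map $-\theta$ extends to anti-involutions of $\U$ and of $\cR$, the latter fixing $\hbar$. We denote both by $\tau$. An element is \emph{even} or \emph{odd} if $\tau$ multiplies it by $1$ or by $-1$. Modulo $\hbar$, an odd element is a function that vanishes on $\p$. Put $r=\dim\cO_K$.

The next lemma is a form of Losev's decomposition; compare \cite[\S6.1]{Los15}.

\begin{lemma}\label{lem:darboux}
The maximal ideal of $\cR$ contains even elements $x_1,\dots,x_r$ and odd elements $y_1,\dots,y_r$ such that
\[
[x_j,x_k]=[y_j,y_k]=0,\qquad[y_j,x_k]=\hbar\delta_{jk}.
\]
Let $\bA$ be the closed $\C[[\hbar]]$-algebra they generate, and let $\cC$ be its centralizer. Then:
\begin{enumerate}
\item $\cR=\bA\widehat\otimes\,\cC$, and $\widehat B=\bA\widehat\otimes B^\flat$ for every Harish-Chandra bimodule $B$, where $B^\flat$ is the centralizer of $\bA$ in $\widehat B$.
\item For a finitely generated $(\g,K)$-module $M$ we have $\widehat M=M^\flat[[x]]$, where $M^\flat$ is the common kernel of the $y_j$.
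\end{enumerate}
\end{lemma}
\begin{proof}
Write $\{\cdot,\cdot\}=\hbar^{-1}[\cdot,\cdot]$. At $\xi_0$ this bracket is a skew form of rank $2r$ on $\g$, for which $\fk$ and $\p$ are isotropic. If $r>0$, choose an odd $y$ and an even $x$ in the maximal ideal such that $\{y,x\}$ is a unit.

The derivation $\{y,\cdot\}$ commutes with $\tau$. Modulo $\hbar$ it is a nonvanishing formal vector field, so it is surjective. Hence we can replace $x$ by an even element of the maximal ideal with $\{y,x\}=1$. The formal Poincar\'e lemma for the commuting derivations $\{x,\cdot\}$ and $\{y,\cdot\}$ splits off the algebra generated by $x,y$. Its centralizer is $\tau$-stable, and we continue by induction. The same derivations act on $\widehat B$, which gives (1).

For (2), note that $\widehat M$ has no $\hbar$-torsion and that $\fk$ acts by zero on $\widehat M/\hbar\widehat M$. So the operators $\partial_j=\hbar^{-1}y_j$ are defined on $\widehat M$. They commute, and $[\partial_j,x_k]=\delta_{jk}$. The series $\sum_\alpha(-x)^\alpha\partial^\alpha/\alpha!$ converges and projects onto $M^\flat$. Taylor's formula gives (2).
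\end{proof}

The $x_j$ restrict to formal coordinates on $\cO_K$ at $\xi_0$. Together with the $y_j$ they restrict to formal coordinates on $\cO_\C$. Let $M$ and $B$ be killed by ideals in $\Prim_\cO$. Reducing modulo $\hbar$, we see that $M^\flat$ and $B^\flat$ are free $\C[[\hbar]]$-modules, with
\begin{equation}\label{eq:ranks}
\dim M^\flat_\KK=\mult(M),\qquad\dim B^\flat_\KK=\dim B_\dagger .
\end{equation}

For $I\in\Prim_\cO$ put $\cC_I=(\cC/I^\flat)_\KK$. Then $(\cR/\widehat I\,)_\KK=\bA_\KK\otimes\cC_I$, and $\bA_\KK$ is central simple over $\KK$. So simple $\cC_I$-modules $V$ correspond to maximal ideals $\fP_V\subset\cR_\KK$ containing $\widehat I$. The group $\widetilde Q$ fixes $\xi_0$ and acts on $\cR$.

\begin{lemma}\label{lem:simples}
The algebra $\cC_I$ is semisimple. It has $n(I)$ simple modules, each of dimension $d(I)$. The group $Q$ permutes the ideals $\fP_V$ transitively, and $Q^\circ$ fixes them.
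\end{lemma}
\begin{proof}
The point $\xi_0$ is conjugate to every nonzero multiple of $f$ under the group $SL_2(\C)$ of the triple, which commutes with $Q$. So Losev's decomposition theorem applies to $\cR$. It expresses $\cR[\hbar^{1/2}]$, $Q$-equivariantly, as the completed tensor product of a formal Weyl algebra and the completed Rees algebra of $\W$. It identifies $(\cR/\widehat I\,)_\KK$ with the tensor product of a central simple algebra and $(\U/I)_\dagger$ \cite[\S2.3, \S3]{Los11}.

All claims except the one on dimensions now follow from Theorem \ref{thm:dagger}\eqref{d:prim}. Reduce the image of $\cR[\hbar^{1/2}]$ in $\cR_\KK/\fP_V$ modulo $\hbar^{1/2}$, and take its multiplicity along $\cO_\C$. Losev's decomposition gives $d(I)^2$, and ours gives $(\dim V)^2$.
\end{proof}

\subsection{Spherical vectors}
Let $\cP=\cR/\cR\fk$ be the completed Rees module of $\U/\U\fk$. By Lemma \ref{lem:darboux}, $\cP=\cP^\flat[[x]]$, where $\cP^\flat\cong\cP/\sum x_j\cP$ as a $\cC$-module.

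Modulo $\hbar$, the module $\cP^\flat$ is a quotient of $\cR/(\hbar,x,y)=\cC/\hbar\cC$ in which all odd elements vanish. So the class of $1$ generates $\cP^\flat$. We get $\cP^\flat=\cC/J$ for a left ideal $J$ such that
\begin{equation}\label{eq:odd}
\cC^{\rm odd}\subset J+\hbar\,\cC .
\end{equation}

For a simple $\cC_I$-module $V$ put $V^J=\{v\in V:Jv=0\}$. We have $\cP/\widehat I\cP=(\cC/(I^\flat+J))[[x]]$, and
\begin{equation}\label{eq:dec}
\cC_I/\cC_IJ\cong\bigoplus_V V\otimes(V^J)^* .
\end{equation}
It follows that
\begin{equation}\label{eq:crit}
V^J\ne0\quad\Longleftrightarrow\quad\fP_V+\cR_\KK\fk\ne\cR_\KK .
\end{equation}
The condition on the right does not involve the choice of the $x_j$ and $y_j$.

Let $V^\tau$ be the dual space of $V$, with the action $w\cdot\phi=\phi\circ\tau(w)$. It corresponds to the ideal $\tau(\fP_V)$.

\begin{lemma}\label{lem:dual}
Let $\cO$ be full. If $V^J\ne0$, then $(V^\tau)^J\ne0$.
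\end{lemma}
\begin{proof}
By Duflo's theorem \cite[Kap.~7]{Jan}, every primitive ideal is the annihilator of a simple highest weight module. Such a module has a nondegenerate contravariant form. So the anti-automorphism $-C$ preserves every primitive ideal, and $\tau(I)=C\theta(I)$.

Both $-C$ and $\tau$ preserve $\cO_\C$, and hence so does $C\theta$. By the conjugacy of $\mathfrak{sl}_2$-triples, some $\gamma\in\widetilde Q$ differs from $C\theta$ by an inner automorphism. Then $\gamma^{-1}\tau(\fP_V)$ contains $\widehat I$.

By Lemma \ref{lem:simples}, we have $\tau(\fP_V)=k(\fP_V)$ for all $k$ in some connected component of $\widetilde Q$. By fullness we can choose $k$ commuting with $\theta$. Then $k$ preserves $\fk$, and the lemma follows from \eqref{eq:crit} for the ideals $I$ and $k(I)$.
\end{proof}

\begin{lemma}[The key lemma]\label{lem:key}
If $(V^\tau)^J\ne0$, then $\dim V^J\le1$.
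\end{lemma}
\begin{proof}
Fix a nonzero $\phi\in(V^\tau)^J$. For a nonzero $v\in V^J$, define $c:\cC\to\KK$ by $c(w)=\phi(wv)$. This functional vanishes on the left ideal $J$ and on the right ideal $\tau(J)$.

Taking odd parts in \eqref{eq:odd} gives $\cC^{\rm odd}\subset J+\tau(J)+\hbar\,\cC^{\rm odd}$. Hence $c(\cC^{\rm odd})=\hbar\,c(\cC^{\rm odd})$. This $\C[[\hbar]]$-module is finitely generated, because $c$ factors through $\cC/I^\flat$. By Nakayama's lemma it is zero. Thus $c\circ\tau=c$.

Extend $c$ to $\cC_\KK$. Since $V$ is simple, for $w\in\cC_\KK$ we have
\[
wv=0\iff c(\cC_\KK w)=0\iff c(\tau(w)\cC_\KK)=0\iff\phi\circ\tau(w)=0 .
\]
So all nonzero vectors of $V^J$ have the same annihilator. The map $\cC_\KK\to\End_\KK(V)$ is onto by Burnside's theorem, so these vectors are proportional.
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{thm:alg}]
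By Lemmas \ref{lem:dual} and \ref{lem:key}, $\dim V^J\le1$ for every $V$. So the module \eqref{eq:dec} is multiplicity free. Since $\widehat{M_I}$ is a quotient of $\cP/\widehat I\cP$, the module $(M_I)^\flat_\KK$ is multiplicity free too. Now apply \eqref{eq:ranks} and Lemma \ref{lem:simples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
The space $\pi^\flat_\KK$ is a $\cC_I$-module of dimension $\mult(\pi)$. So $d(I)$ divides $\mult(\pi)$.

Take $I'$ and $B$ from Lemma \ref{lem:link}. Give $\pi$ the filtration induced by the surjection $B\otimes_\U M_{I'}\to\pi$. Completing and reducing modulo the $x_j$, we obtain a surjection $B^\flat\otimes_\cC(M_{I'})^\flat\to\pi^\flat$. We have just seen that $(M_{I'})^\flat_\KK$ is multiplicity free. By \eqref{eq:ranks} and Lemma \ref{lem:B},
\[
\mult(\pi)\le\frac{\dim B_\dagger}{d(I')}=d(I)\sum_{V,V'}\dim\rho_{V,V'}\le|A|\,d(I).\qedhere
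\]
\end{proof}

\section{The decay of Whittaker functions (Theorem \ref{thm:an})}\label{sec:an}

\subsection{Setup}\label{ss:setup}
Here $G$ is semisimple and $\cO$ is arbitrary. Let $X=G/K$, with base point $x_0$. Put $L=Z_G(h)$, $N=\exp\fn_\R$ and $P=LN$.

Let $R=Z_G(e,h,f)$. Write its Iwasawa decomposition as $R=S\,(R\cap K)$, with $S$ connected, solvable and split. Such a group preserves a real Lagrangian in $\g_1$, and we take this Lagrangian for $\fy$. Then $S$ normalizes $(U,\psi)$, and its Lie algebra $\mathfrak s$ maps to $\W$.

We use the following two lemmas, which are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:rigid}
Let $f'$ lie in the closure of $\Ad(L)f$. Let $\xi\in\overline{\cO_\C}\cap\p\cap(if'+\g_{\ge-1})$, and assume that $\re\xi=-h$. Then $\xi=-h+i(f'-\theta f')$ and $f'\in\Ad(L\cap K)f$.
\end{lemma}

\begin{lemma}\label{lem:trans}
We have $[\g,\xi_0]\cap\p\cap\fu^\perp=0$.
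\end{lemma}

Put $\Lambda=\overline{\cO_\C}\cap\p\cap(\xi_0+\fu^\perp)$. By Lemma \ref{lem:trans}, $\xi_0$ is an isolated point of $\Lambda$. By Lemma \ref{lem:rigid}, it is the only point of $\Lambda$ with real part $-h$. The real and imaginary parts of a nilpotent element of $\p$ have equal norms, so $\re$ is proper on $\Lambda$. We can therefore fix $\varepsilon_0>0$ such that
\begin{equation}\label{eq:eps}
\xi\in\Lambda,\quad|\re\xi+h|\le\varepsilon_0\quad\Longrightarrow\quad\xi=\xi_0 .
\end{equation}

Let $\mathfrak a$ be the ideal of the symmetric algebra $\operatorname{Sym}(\g)$ generated by $\gr(I+\U\fk)$ and $\fu_\psi$. Its zero set lies in $\Lambda$. Let $\mathcal A$ be the localization of $\operatorname{Sym}(\g)/\mathfrak a$ at $\xi_0$.

On $\cO_K$, the equivariant sheaf $\gr M_I$ has a finite filtration by vector bundles whose ranks add up to $\mult(M_I)$. By Lemma \ref{lem:trans}, $\fu_\psi$ generates the maximal ideal of the local ring of $\cO_K$ at $\xi_0$. Hence
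\begin{equation}\label{eq:length}
\dim\mathcal A\le\mult(M_I).
\end{equation}

Fix a finite-dimensional $\W$-submodule $\Omega\subset\Wh(M_I)$. Since $\Wh(M_I)$ is the union of such submodules, it suffices to prove that $\dim\Omega\le\dim\mathcal A$.

We identify $\ell\in\Omega$ with the function $F(gx_0)=\ell(gv_0)$, which determines $\ell$. The space $\Omega$ is stable under $\mathfrak s$, and hence under $S$. By moderate growth, there is a constant $C_0$ such that
\begin{equation}\label{eq:growth}
|\ell(gv)|\le C_{\ell,v}\,e^{C_0\dist(gx_0,x_0)}\qquad(\ell\in\Omega,\ v\in M_I,\ g\in G).
\end{equation}

\subsection{Rescaled limits}
We let $\operatorname{Sym}(\g)$ act on functions on $\p_\R$ by differential operators with constant coefficients, through $\g/\fk\cong\p$.

\begin{lemma}\label{lem:blow}
Let $\Phi_t$ be a sequence of left translates of elements of $\Omega$. Let $\lambda_t\to\infty$, and let $Y_t\in\p_\R$ satisfy $Y_t/\lambda_t\to0$. Suppose that the functions
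\[
H_t(Y)=\Phi_t\big(\exp((Y_t+Y)/\lambda_t)\,x_0\big)
\]
are locally uniformly bounded. Then a subsequence converges in $C^\infty(\p_\R)$ to a harmonic function $H$ killed by $\gr(I+\U\fk)$. In these coordinates, $\lambda_t^{-1}$ times the vector field on $X$ defined by $Z\in\g$ converges to the constant vector field $Z$.
\end{lemma}
\begin{proof}
The $\Phi_t$ are eigenfunctions of the Laplacian with a fixed eigenvalue. The rescaled equations converge to the Euclidean Laplace equation. Interior elliptic estimates give a convergent subsequence with a harmonic limit.

Let $u\in\U$ have order $m$. Right differentiation by $u$ of a function on $G/K$, evaluated along $\exp\p_\R$, is a differential operator of order at most $m$ with smooth coefficients. Its part of order $m$ at the origin is the symbol of $u$. So after rescaling and division by $\lambda_t^m$ it converges to that symbol. For $u\in I+\U\fk$ the operator kills $\Phi_t$. The assertion on vector fields follows in the same way.
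\end{proof}

\begin{lemma}\label{lem:liou}
Let $H\ne0$ be a harmonic function on $\p_\R$ with $|H(Y)|\le Ce^{\kappa(a,Y)+\varepsilon|Y|}$, where $a\in\p_\R$ and $\varepsilon\ge0$. Let $\Sigma$ be the set of zeros $\xi\in\p$ of the annihilator of $H$ that satisfy $|\re\xi-a|\le\varepsilon$. Then $\Sigma$ is not empty. A polynomial without zeros on $\Sigma$ acts injectively on $\operatorname{Sym}(\g)H$.
\end{lemma}
\begin{proof}
Consider the functions that are killed by the annihilator of $H$ and satisfy a bound of the given form. They form a nonzero Banach space under the weighted supremum norm. By the gradient estimate for harmonic functions, the derivatives $\partial_Y$ are bounded operators on it. They generate a commutative unital Banach algebra.

A character of this algebra sends $\partial_Y$ to $\kappa(\xi,Y)$ for some zero $\xi$ of the annihilator. The operator $\exp\partial_Y$ is translation by $Y$, so its norm is at most $e^{\kappa(a,Y)+\varepsilon|Y|}$. Hence $\xi\in\Sigma$. Both assertions follow, since characters exist and an element killed by no character is invertible.
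\end{proof}

\subsection{Weighted maxima}
Define $b:X\to\R$ by
\[
b(nlx_0)=\sum_j j\log\big|\det(\Ad l|_{\g_j})\big|\qquad(n\in N,\ l\in L).
\]
Then $b(px)=b(px_0)+b(x)$ for $p\in P$, and the differential of $b$ at $x_0$ is $\kappa(h,\cdot)$. With $f_l=\Ad(l^{-1})f$ we have
\begin{equation}\label{eq:b}
e^{b(nlx_0)}=\text{const}\cdot\prod_{j>0}\big|\det\big((\ad f_l)^j:\g_j\to\g_{-j}\big)\big|^j .
\end{equation}
In particular $b$ is $R$-invariant. Put $\delta(x)=\dist(x,Ux_0)$ and $a_t=\exp(\frac12\log t\cdot h)$.

Let $t\to\infty$ along a sequence. We pass to subsequences freely. For each $t$ choose any nonzero $F^{(t)}\in\Omega$, and put $F_t(x)=F^{(t)}(a_tx)$. Then $F_t(\exp(Z)x)=e^{t\psi(Z)}F_t(x)$ for $Z\in\fu_\R$. Consider the $U$-invariant functions
\[
\Theta_{t,\varepsilon}(x)=|F_t(x)|\,e^{t(b(x)-\varepsilon\delta(x))} .
\]

\begin{lemma}\label{lem:max}
If $t\varepsilon>C_0$, then $\Theta_{t,\varepsilon}$ attains its maximum.
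\end{lemma}
\begin{proof}
For real $Z\in\g_2$, the $m$-th right derivative of $F_t$ along $Z$ at $nl$ is $(it\kappa(f_l,Z))^mF_t(nlx_0)$. Apply \eqref{eq:growth} to this derivative, whose absolute value is $U$-invariant. We get
\[
(1+|f_l|)^m|F_t(x)|\le C_{m,t}\,e^{C_0\delta(x)}\qquad(x=nlx_0)
\]
for every $m$. By \eqref{eq:b}, $\Theta_{t,\varepsilon}\le C_te^{(C_0-t\varepsilon)\delta}$. Finally, $\delta$ is proper on $U\backslash X$.
\end{proof}

\begin{prop}\label{prop:loc}
Let $z_t$ be a maximum point of $\Theta_{t,\varepsilon_0}$. Then $\delta(z_t)\to0$ along a subsequence.
\end{prop}
\begin{proof}
We first use the weaker weight $\varepsilon_t=t^{-1/2}$. Let $x_t=p_tx_0$ be a maximum point of $\Theta_{t,\varepsilon_t}$, with $p_t\in Nl_t$ and $l_t\in L$. Then
\begin{equation}\label{eq:local}
|F_t(p_tx)|\le|F_t(x_t)|\,e^{-tb(x)+t\varepsilon_t\dist(x,x_0)}\qquad(x\in X).
\end{equation}
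For any $\lambda_t\ge t$ we may thus apply Lemma \ref{lem:blow} to $\Phi_t=F_t(p_t\,\cdot)/F_t(x_t)$ and $Y_t=0$. The limit satisfies $H(0)=1$. An element $Z\in\fm$ multiplies $\Phi_t$ by $it\kappa(f_{l_t},Z)$.

\emph{Step 1: the $L$-component.} Suppose that $|f_{l_t}|\to\infty$, and take $\lambda_t=t|f_{l_t}|$. By \eqref{eq:local}, $H$ is bounded, and hence constant. But $ZH=i\kappa(f',Z)H$ for $Z\in\fm$, where $f'\in\g_{-2}$ is a unit vector. This is a contradiction.

So we may assume that $f_{l_t}\to f'$, and we take $\lambda_t=t$. Now $|H(Y)|\le e^{-\kappa(h,Y)}$. Lemma \ref{lem:liou} gives a zero $\xi$ of the annihilator of $H$ with $\re\xi=-h$. It lies in $\overline{\cO_\C}\cap\p\cap(if'+\g_{\ge-1})$. By Lemma \ref{lem:rigid}, $f'\in\Ad(L\cap K)f$.

We may multiply $p_t$ on the right by elements of $L\cap K$. So we can first arrange that $f'=f$. The orbit map $L\to\g_{-2,\R}$ at $f$ is a submersion with stabilizer $R$. Hence $l_t\in R\,l'_t$ with $l'_t\to1$. Since $R=S(R\cap K)$, we can then arrange that $l_t=s_tl'_t$ with $s_t\in S$ and $l'_t\to1$. We may also multiply $p_t$ on the left by elements of $U$. Thus we can assume that
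\[
p_t=s_t\exp(Z_t)\,l'_t ,
\]
where $Z_t$ lies in a fixed real complement of $\fy$ in $\g_1$.

\emph{Step 2: the $N$-component.} Form $H$ and $\xi$ again with these $p_t$. Now $\xi=\xi_0$, by Lemma \ref{lem:rigid}. For $Y\in\fy$, the vector field of $\Ad(l'_t)^{-1}Y$ multiplies $\Phi_t$ by $it\kappa(f,[Z_t,Y])$. Evaluating at the origin, we see that $i\kappa(f,[Z_t,Y])$ converges to a number $c_Y$, and $YH=c_YH$. Hence $c_Y=\kappa(\xi_0,Y)=0$. Since $\fy$ is Lagrangian, $Z_t\to0$. Therefore
\[
x_t=s_ty_t\quad\text{with}\quad y_t\to x_0 .
\]

\emph{Step 3: removing $s_t$.} Put $D_t=\dist(s_tx_0,x_0)$. The projection $nlx_0\mapsto lx_0$ does not increase distances, so $\delta(x_t)\ge D_t-o(1)$. Also $b(x_t)=b(y_t)=o(1)$.

The operator by which $s_t$ acts on $\Omega$ lies in the image of the enveloping algebra of $\mathfrak s$. By \eqref{eq:growth}, its norm is $O(e^{C_0D_t})$. So it is a combination of finitely many fixed differential operators, with coefficients $O(e^{C_0D_t})$. These operators, and $s_t$, commute with $a_t$. Elliptic estimates on the ball of radius $1/t$ about $y_t$ now give a constant $C$ and points $y'_t\to x_0$ such that
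\[
|F_t(s_ty_t)|\le C\,t^C e^{C_0D_t}|F_t(y'_t)| .
\]
Since $t\varepsilon_t\ge C_0$ for large $t$, we conclude that
\[
\max\Theta_{t,\varepsilon_t}\le e^{o(t)}|F_t(y'_t)|\le e^{o(t)}\,\Theta_{t,\varepsilon_0}(z_t).
\]
On the other hand, $\Theta_{t,\varepsilon_0}(z_t)\le e^{-t(\varepsilon_0-\varepsilon_t)\delta(z_t)}\max\Theta_{t,\varepsilon_t}$. The two inequalities give $\delta(z_t)\to0$.
\end{proof}

The function $\delta$ has a corner along $Ux_0$. We use this to improve $\delta(z_t)=o(1)$ to $\delta(z_t)=O(1/t)$.

\begin{prop}\label{prop:limit}
There are scalars $c_t$ such that, along a subsequence, $c_tF_t(\exp(Y/t)x_0)$ converges in $C^\infty(\p_\R)$ to a nonzero harmonic function. This function is killed by the kernel of $\operatorname{Sym}(\g)\to\mathcal A$.
\end{prop}
\begin{proof}
Translate $z_t$ by $U$ so that $\delta(z_t)=\dist(z_t,x_0)$, and write $z_t=\exp(Y_t/t)x_0$. By Proposition \ref{prop:loc}, $Y_t/t\to0$. Put
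\[
H_t(Y)=F_t\big(\exp((Y_t+Y)/t)x_0\big)/F_t(z_t).
\]
Since $z_t$ is a maximum point and $\delta\le\dist(\cdot,x_0)$, we have, locally uniformly,
\[
|H_t(Y)|\le\exp\big(-\kappa(h,Y)+\varepsilon_0(|Y_t+Y|-|Y_t|)+o(1)\big).
\]
Lemma \ref{lem:blow} gives a limit $H$ with $H(0)=1$. An element $Z\in\fu$ multiplies $F_t$ by $t\psi(Z)$, so $H$ is killed by $\mathfrak a$.

Suppose that $|Y_t|\to\infty$ and $Y_t/|Y_t|\to\omega$. Then $|H(Y)|\le e^{\kappa(-h+\varepsilon_0\omega,Y)}$. Lemma \ref{lem:liou}, with $\varepsilon=0$, gives $\xi\in\Lambda$ with $\re\xi=-h+\varepsilon_0\omega$. This contradicts \eqref{eq:eps}.

So we may assume that $Y_t\to Y_\infty$. We have $|H(Y)|\le e^{-\kappa(h,Y)+\varepsilon_0|Y|}$. By Lemma \ref{lem:liou} and \eqref{eq:eps}, every polynomial that does not vanish at $\xi_0$ acts injectively on $\operatorname{Sym}(\g)H$. If $q$ maps to zero in $\mathcal A$, then $q'q\in\mathfrak a$ for such a polynomial $q'$, and so $qH=0$. The translate $H(Y-Y_\infty)$ is the required limit.
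\end{proof}

\subsection{Proof of Theorem \ref{thm:an}}
Let $m=\dim\mathcal A$. The map $\operatorname{Sym}(\p)\to\mathcal A$ is onto, so we can choose homogeneous polynomials $q_1,\dots,q_m$ whose images span $\mathcal A$.

Suppose that $\dim\Omega>m$. For each $t$ we can then choose $F^{(t)}\ne0$ such that the $m$ derivatives $q_j$ of the function $Y\mapsto F_t(\exp(Y)x_0)$ vanish at $Y=0$. By homogeneity, the limit $H$ of Proposition \ref{prop:limit} satisfies $(q_jH)(0)=0$ for all $j$.

The functional $q\mapsto(qH)(0)$ factors through $\mathcal A$, so it vanishes identically. Since $H$ is real analytic, $H=0$. This is a contradiction. Hence $\dim\Omega\le m$, and \eqref{eq:length} finishes the proof. \qed

\appendix

\section{Proofs of Lemmas \ref{lem:rigid} and \ref{lem:trans}}\label{app}

The first proof uses the lower bound for the moment map on a nilpotent orbit. This bound also underlies the treatment of the Kostant--Sekiguchi correspondence in \cite{SV99}.

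\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Write $\xi=-h+iy$ with $y\in\p_\R$. Then $y\in\g_{-2}+\dots+\g_2$, so $|[h,y]|\le2|y|$. From $\kappa(\xi,\xi)=0$ we get $|y|=|h|$ and $|\xi|^2=2|h|^2$. Thus $\mu=[\xi,\bar\xi]=2i[h,y]$ satisfies $|\mu|\le4|h|$.

Every element of $\overline{\cO_\C}$ is conjugate to an element of $\g_{\ge2}$ under the compact real form. Let $h'$ be the corresponding conjugate of $h$. Then $|h'|=|h|$, the operator $\ad h'$ is self-adjoint, and $\xi$ lies in the sum of its eigenspaces with eigenvalues at least $2$. Hence
\[
4|h|^2\ge|\mu|\,|h'|\ge\kappa(\mu,h')=\kappa([h',\xi],\bar\xi)\ge2|\xi|^2=4|h|^2 .
\]
So equality holds throughout. This gives $y\in\g_{-2}+\g_2$, $\mu=4h'$ and $[h',\xi]=2\xi$.

Therefore $y=e'+f'$ with $e'=-\theta f'$, and $h'=i(e'-f')$. The relation $[h',\xi]=2\xi$ becomes $[e',f']=h$. So $(e',h,f')$ is an $\mathfrak{sl}_2$-triple, and $\Ad(L)f'$ is open in $\g_{-2,\R}$. It must then meet $\Ad(L)f$.

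Thus $f'=\Ad(l)f$ and $e'=\Ad(l)e$ for some $l\in L$. Write $l=k\exp Z$ with $k\in L\cap K$ and $Z\in\g_0\cap\p_\R$. Applying $\theta$, we see that $\theta(l)^{-1}l=\exp2Z$ fixes $e$ and $f$. Since $\ad Z$ is self-adjoint, $[Z,f]=0$. Hence $f'=\Ad(k)f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trans}]
Let $w=\exp(\frac\pi2\ad(e-f))$. The automorphism $\theta w^{-1}$ has finite order and fixes the triple. Decompose $\g$ into irreducible $\mathfrak{sl}_2$-modules on each of which $\theta=\lambda w$ for a scalar $\lambda$. The subspaces $[\g,\xi_0]$, $\p$ and $\g_{\ge-1}$ are compatible with this decomposition.

Realize a summand as the polynomials of degree $n$ in $x,y$, with $e=x\partial_y$ and $f=y\partial_x$. Then $wx=-y$ and $wy=x$. Put $z=x-iy$ and $\bar z=x+iy$. We have $\xi_0=-2z\,\partial_{\bar z}$, and $w$ multiplies $z^j\bar z^{n-j}$ by $(-1)^ji^n$.

Let $\zeta\ne0$ be an element of this summand lying in $[\g,\xi_0]\cap\p\cap\g_{\ge-1}$. It is a combination of the $z^j\bar z^{n-j}$ with $1\le j\le n$ and $j$ of a fixed parity. It is also divisible by $x^{\lfloor n/2\rfloor}$. A nonzero polynomial in one variable with at most $k$ terms has no nonzero root of multiplicity $k$ or more. Apply this in the variable $z/\bar z$. It follows that $n=2m+1$ is odd, that $j$ is odd, and that $\zeta$ is not divisible by $x^{m+1}$.

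So the $\g_{-1}$-component $v$ of $\zeta$ is a nonzero multiple of $x^my^{m+1}$, and $\lambda=i^{-n}$. Then $\theta(x^my^{m+1})=-i\,x^{m+1}y^m$, and hence
\[
v=\Big[f,\ \frac{i}{m+1}\,\theta v\Big].
\]

Now let $\zeta$ be any nonzero element of $[\g,\xi_0]\cap\p\cap\fu^\perp$. It lies in $\g_{\ge-1}$. By the above, its $\g_{-1}$-component $v$ is nonzero. Write $v=\sum v_m$ according to the $\mathfrak{sl}_2$-isotypic components of $\g$, which are mutually orthogonal. Then $v=[f,Y]$ with $Y=\sum\frac i{m+1}\theta v_m$, and
\[
\kappa(Y,\bar v)=-i\sum_m\frac{|v_m|^2}{m+1}\ne0 .
\]
But $v\perp\fy$ and $\fy$ is Lagrangian, so $Y\in\fy$. Also $\bar v\perp\fy$, because $\fy$ is defined over $\R$. This is a contradiction.
\end{proof}

\end{document}
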